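\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\ddc}{dd^c}
\newcommand{\dx}{i\partial x\wedge\bar\partial x}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\done}{\hfill\rule{2.1mm}{2.1mm}\medskip}
\def\ke{{K\"{a}hler-Einstein }}
\begin{document}
\title{{\bf Degeneration of \ke Manifolds:}\\
{\Large{\bf The Optimal Rate of Convergence}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that along every stable degeneration of canonically polarized manifolds the \ke metrics converge at the rate $|\log|t||^{-2}$, and we compute the term of this order. It is non-zero exactly when the central fibre is not normal. For surfaces we find the exact exponent. It is $2$, $3$ or $1+\sqrt5$, unless all singularities of the central fibre are quotient singularities, in which case the error is at most a power of $|t|$.
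\end{abstract}

\section{Introduction}
Let $\pi:\X\to B$ be a flat projective family over a disc, with connected fibres $X_t$ of dimension $n\ge2$. It is called a {\bf stable degeneration} if $X_t$ is smooth for $t\ne0$, $X_0$ is singular and semi-log canonical, and $K_{\X/B}$ is an ample $\mathbb Q$-Cartier divisor. After base change, every algebraic family of canonically polarized manifolds over a punctured curve has a smooth or stable filling (\cite{HX}). Let $g_t$ be the \ke metric of $X_t$, with K\"ahler form $\omega_t=-{\rm Ric}(\omega_t)$.

Tian (\cite{Tian}) proved that $g_t$ converges to a \ke metric $g_0$ on the regular part $X_0^{\rm reg}$ for normal crossing degenerations without triple points. After work of Leung-Lu (\cite{LL}) and of Ruan on general normal crossings, Ruan (\cite{Ruan}) proved this for toroidal degenerations, which are stable after base change. Song (\cite{Song}) treated all stable degenerations, and Song-Sturm-Wang (\cite{SSW1}) treated bases of any dimension. The limit is the metric constructed by Berman-Guenancia (\cite{BG}). These theorems give no rate of convergence. For curves, Obitsu-Wolpert (\cite{OW}) showed that the first correction is $|\log|t||^{-2}$ times a sum of Eisenstein series. Fu-Hein-Jiang (\cite{FHJ}) obtained estimates by gluing for a family of sextic surfaces acquiring one simple elliptic point.

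Put $\tau=-\log|t|^2$. We compare the metrics through embeddings $F_t$ of compact subsets of $X_0^{\rm reg}$ into $X_t$ that depend smoothly on $t$ and are inclusions at $t=0$. Two choices differ by $O(|t|)$. Our first theorem (proved in section 6) makes no assumption on the singularities.

\begin{theorem}
\label{A}
For every stable degeneration there is a smooth function $E$ on $X_0^{\rm reg}$ with $\tr_{\omega_0}i\partial\bar\partial E=E$ such that
\[
F_t^*\omega_t=\omega_0+\tau^{-2}\,i\partial\bar\partial E+o(\tau^{-2})\quad\text{in }C^\infty_{\rm loc}(X_0^{\rm reg}).
\]
(1) If $X_0$ is not normal, then $E>0$ everywhere. Hence $\|F_t^*g_t-g_0\|_{C^j(K)}\sim\tau^{-2}$ for every $j$ and every non-empty compact $K\subset X_0^{\rm reg}$.\\
(2) If $X_0$ is normal and its singular set has codimension $d\ge2$, then $E=0$ and $F_t^*g_t-g_0=o(\tau^{-d})$ in $C^\infty_{\rm loc}$.
\end{theorem}

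The function $E$ is given by formula (\ref{Eis}), an analogue of the Eisenstein series.

In this generality there is no approximate metric of bounded geometry, and we use no model near the singular points of codimension two or more. The proof has three steps. In section 3 we show that these points contribute $o(\tau^{-2})$ to the integrals that matter. In section 4 we compare $\omega_t$ with a product metric over a large part of the double locus. In section 5 we deduce the sharp average decay of the Green function. The comparison in section 4 uses a convexity argument suggested by the Berndtsson-Lempert proof of the Ohsawa-Takegoshi theorem (\cite{BL}).

Theorem \ref{A} leaves open the exact rate when $X_0$ is normal. One might expect integer powers of $\tau^{-1}$, as for curves. Our second theorem (proved in section 7) shows that this is false, and settles the case of surfaces. A normal log canonical surface singularity is a quotient singularity, or a finite quotient of a simple elliptic singularity ({\bf elliptic type}), or a finite quotient of a cusp singularity ({\bf cusp type}).

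\begin{theorem}
\label{B}
Let $\pi$ be an algebraic stable degeneration of surfaces. If $X_0$ is normal with only quotient singularities, then $F_t^*g_t-g_0=O(|t|^c)$ in $C^\infty_{\rm loc}$ for some $c>0$. Otherwise, for every $j$ and every sufficiently large compact $K\subset X_0^{\rm reg}$,
\[
\max_{|t|=\epsilon}\|F_t^*g_t-g_0\|_{C^j(K)}\sim|\log\epsilon|^{-\kappa}\qquad(\epsilon\to0),
\]
where
\[
\kappa=\begin{cases}
2&\text{if $X_0$ is not normal,}\\
3&\text{if $X_0$ is normal and has a point of elliptic type,}\\
1+\sqrt5&\text{in the remaining case.}
\end{cases}
\]
\end{theorem}

For example, $\kappa=1+\sqrt5$ for the quintics $w^2xyz+w(x^4+y^4+z^4)+f_5(x,y,z)=tw^5$ with $f_5$ general. The exponent $3$ agrees with the model neck in \cite{FHJ}. We do not determine the exact exponent for normal central fibres when $n\ge3$.\\

{\bf Note on notation:} Positive constants $c,C$ are independent of $t$ and of the scale $R$ used below, and $f\sim g$ means $cg\le f\le Cg$. We write $\omega=\omega_t$, $\ddc=i\partial\bar\partial$, $\Delta=\tr_\omega\ddc$ and $|\nabla f|^2=\tr_\omega i\partial f\wedge\bar\partial f$. Unless stated otherwise, derivatives are taken along a fibre, and functions are integrated over its regular part against $\omega^n$. We shrink $B$ freely.

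\section{Stable degeneration}
\subsection{Distance functions}
Embed $\X\subset\mathbb P^M\times B$ by sections $\Omega_j$ of $m_0K_{\X/B}$. The background volume form and K\"ahler form on the fibres are
\[
\mu=\Big(\sum|\Omega_j|^2\Big)^{1/m_0},\qquad\chi=\ddc\log\mu .
\]
For an algebraic set $V\subset X_0$, take homogeneous polynomials $f_i$ of one degree that generate its ideal sheaf in $\mathbb P^M$, and put
\[
y_V=C-\log\Big(|t|^2+\sum\|f_i\|^2\Big)\ge3,\qquad y_\emptyset=3.
\]
Then $\ddc y_V\le C\chi$. Let $\Sigma$ be the singular set of $X_0$ and let $\rho=y_\Sigma$. Note that $\rho\le\tau+C$ on $X_t$.

By the \L ojasiewicz inequality, the fibre through a point of $\X\setminus\Sigma$ is a graph with bounded slope over a ball of radius $e^{-C\rho}$, and the shortest lift of $\partial/\partial t$ has $C^j$ norm at most $e^{C_j\rho}$. We define $F_t$ by the flow of this lift along rays. For small $c_0$, the map $F_t$ is defined on $X_0\cap\{\rho\le2c_0\tau\}$, is within $e^{-\tau/4}$ of the inclusion in $C^6$, and covers $X_t\cap\{\rho\le c_0\tau\}$. We will decrease $c_0$ finitely many times.

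\subsection{Necks}
\begin{lm}
\label{chart}
There are an algebraic set $Z\subset\Sigma$ with $\dim Z\le n-2$, such that $S=\Sigma\setminus Z$ is empty or smooth of pure dimension $n-1$, a locally constant $k:S\to\mathbb Z_{>0}$, and a constant $A_0$ with the following property. Put $y=y_Z$. Each $a\in S$ has a neighborhood in $\X$, containing the ball of radius $e^{-Cy(a)}$, with a chart onto
\[
\{(\xi,z,z',t)\in S\times\mathbb C^3:\ zz'=t^k,\ \ {\rm dist}(\xi,a),|z|,|z'|,|t|<e^{-A_0y(a)}\},
\]
in which $S=\{z=z'=t=0\}$. On overlaps the maps $\xi$ agree, and $z,z'$ agree up to sign and interchange. Let $\mu_S=(\sum|{\rm Res}\,\Omega_j|^2)^{1/m_0}$ and $x=-\log|z|^2$. Then
\begin{equation}
\label{q}
\mu=2n\,e^q\,\xi^*\mu_S\wedge\dx,\qquad|q|\le C.
\end{equation}
The chart, its inverse and $q$ have Lipschitz constants at most $e^{Cy(a)}$.
\end{lm}
\pf In codimension one $X_0$ has only nodes. A general linear projection to $\mathbb P^{n+1}$ maps $\X$ birationally onto a hypersurface $P(p,\zeta,\eta,t)=0$, where $p\in\mathbb C^{n-1}$ and $P$ is a polynomial with coefficients holomorphic in $t$. Put the components of $\Sigma$ of dimension at most $n-2$ into $Z$. The following hold at general points of the other components, and we add to $Z$ the points where one of them fails: the point is a node at finite distance; the projection is an isomorphism over its image; $p|_\Sigma$ is \'etale; $P_{\eta\eta}$ and the Hessian determinant of $P$ in $(\zeta,\eta)$ are non-zero.

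Define $\xi=(p|_S)^{-1}\circ p$. Weierstrass preparation in $\eta$, followed by preparation of the discriminant in $\zeta$, puts the equation in the form
\[
\eta'^2=(\zeta-\alpha(\xi,t))^2-t^kb(\xi,t),\qquad b(\cdot,0)\not\equiv0.
\]
Here $\alpha,k,b$ are unique and $\eta'$ is unique up to sign. The Taylor coefficients of $\alpha$ and $b$ are rational expressions in those of $P$, whose denominators are the non-zero quantities above. Thus $b(\cdot,0)$ is a regular function, and we add its zeros to $Z$. Put $z,z'=(\zeta-\alpha\pm\eta')/\sqrt b$.

The inverse of the projection, and the ratio of a generator of $m_0K_{\X/B}$ to $(dp\wedge d\zeta/P_\eta)^{m_0}$, are rational functions with coefficients holomorphic in $t$. Enlarge $Z$ so that their denominators, and the numerator of this ratio, have no zeros on $S$. By the \L ojasiewicz inequality, all the quantities required to be non-zero lie between $e^{-Cy(a)}$ and $e^{Cy(a)}$ at $a$. So the preparations and inversions are valid on polydiscs of radius $e^{-Cy(a)}$, with bounds $e^{Cy(a)}$. The Cauchy estimates give the Lipschitz bounds. Finally $q$ is constant on $S$, so it is bounded when $A_0$ is large.
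\done

The {\bf neck} is $\N=\{\rho>Ay\}$, with $A$ so large that the charts cover it. Put $T=k\tau$ and
\[
\ell=\frac T\pi\sin\frac{\pi x}T .
\]
Interchanging $z,z'$ replaces $x$ by $T-x$, so $\ell$ and $\dx$ are well defined on $\N$. On each branch of $X_0$ we take $z$ to be the non-zero coordinate, and $\ell=x$. The lemma gives
\begin{equation}
\label{rho}
y=y(\xi)+O(1),\qquad\rho=\min(x,T-x,\tau)+O(y).
\end{equation}
So $\ell\sim\rho$ on $\N$ if $A$ is large.

Over the double cover $\tilde S\to S$ that separates the branches, $x$ is single valued. There is $A_1$ such that $\{y(\xi)\le Y,\ x_1\le x\le x_2\}$ is a compact subset of the double cover of $\N\cap X_t$ whenever $\min(x_1,T-x_2)\ge A_1Y$. We call such a set a {\bf box}.

Since $X_0$ satisfies Serre's condition $S_2$, it is normal exactly when $S=\emptyset$. It is also connected in codimension one. So if $S\neq\emptyset$, every irreducible component of $X_0$ contains a branch along $S$.

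\subsection{Cut-off functions}
Fix a smooth decreasing function $\theta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $R\ge1$, a smooth form on $X_t$ is called {\bf $R$-small} if it is semipositive and equal to $CR^{-1}\chi+\ddc v$ with $|v|\le C$. For large $C$ an example is
\[
\frac CR\chi+\ddc e^{-y_V/R}\ \ge\ e^{-y_V/R}\Big(\frac{i\partial y_V\wedge\bar\partial y_V}{R^2}+\frac{C\chi-\ddc y_V}R\Big).
\]
Let $\zeta$ be a finite product of functions $\theta(y_{V_i}/R_i)$ or $1-\theta(y_{V_i}/R_i)$ with $R_i\ge cR$. A sum of multiples of such examples is then an $R$-small form $\alpha$ with
\begin{equation}
\label{cut}
i\partial\zeta\wedge\bar\partial\zeta\pm\ddc\zeta\le\alpha .
\end{equation}

\section{Estimates relative to the background metric}
Write $\omega=\chi+\ddc\varphi$ and $\omega^n=e^\varphi\mu$, and let $\varphi_t=\varphi|_{X_t}$. By \cite{Song},
\[
u:=\varphi_t\circ F_t-\varphi_0\longrightarrow0\quad\text{in }C^\infty_{\rm loc}(X_0^{\rm reg}).
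\]
In sections 3 to 5 the uniform estimates are proved for $t\ne0$. They extend to $t=0$ by this convergence and Fatou's lemma.

Lower bounds of the following kind appear in \cite{DGG,SSW2,DFS,Tang}. We give a proof because the coefficient matters in section 7.

\begin{prop}
\label{C0}
$-2n\log\rho-C\le\varphi\le C$.
\end{prop}
\pf Local holomorphic $n$-forms on $\mathbb P^M$ restrict to sections of $K_{\X/B}$. So $\chi^n\le C\mu$, and the upper bound follows at a maximum point.

Take a projective log resolution of the log canonical pair $(\X,X_0)$ that is an isomorphism off $\Sigma$, such that the preimage of $\Sigma$ is a divisor $E_1+\dots+E_J$. Each point lies on at most one non-exceptional component of the central fibre. Suppose that at most $\nu+1$ components of log discrepancy zero pass through any point. Clearly $\nu\le n$. We prove
\begin{equation}
\label{nu}
\varphi\ge-(n+\nu)\log\rho-C .
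\end{equation}
Let $x_i=-\log\|s_{E_i}\|^2\ge1$, and let $\gamma\in(0,1)$ be less than all the positive log discrepancies of these components. For suitable metrics, small $e_i>0$, much smaller $\epsilon>0$ and large $C$, the functions
\[
\lambda_0=C+\sum e_ix_i-\epsilon\sum e^{-\gamma x_i},\qquad\lambda_j=\lambda_0+\epsilon x_j\quad(1\le j\le J)
\]
have the following properties. We have $2n\le\lambda_j\sim\rho$, and on the fibres $\chi-\ddc\lambda_j$ dominates a K\"ahler form of the resolution plus $c\sum e^{-\gamma x_i}i\partial x_i\wedge\bar\partial x_i$. Put $\psi=-\frac{n+\nu}{J+1}\sum_{j=0}^J\log\lambda_j$.

Locally $t=\prod_{i\in I}z_i^{m_i}$. Use this to eliminate one coordinate $z_{i_0}$. Choose the non-exceptional one if there is one, and otherwise one of log discrepancy zero if there is one. Then
\[
\chi+\ddc\psi\ge\frac c\rho\Big(\sum_{i\in I\setminus i_0}\big(|z_i|^{2\gamma}+\rho^{-1}\big)\frac{|dz_i|^2}{|z_i|^2}+\sum_{j\notin I}|dz_j|^2\Big).
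\]
With respect to the same coframe, $\mu$ has density $\sim\prod_{i\in I}|z_i|^{2a_i}$, where $a_i\ge0$ are the log discrepancies. Therefore $(\chi+\ddc\psi)^n\ge c\rho^{-n-\nu}\mu\ge ce^\psi\mu$. The minimum principle gives (\ref{nu}).
\done

It follows that for small $c$ and large $C$ the function $H=\varphi+c\rho+C$ satisfies
\begin{equation}
\label{H}
H\sim\rho,\qquad\ddc H\le\omega-\chi/2,\qquad\Delta H\le n\le H .
\end{equation}

\begin{prop}
\label{poly}
We have $e^{-C\rho}\chi\le\omega\le e^{C\rho}\chi$, and the derivatives of $\varphi$ of order $j$ are at most $e^{C_j\rho}$. Let $v$ be either $u$ on $X_0$ or $-u\circ F_t^{-1}$ on $X_t$, and let $\epsilon_t=e^{-\tau/8}$. Then on $\{\rho\le c_0\tau\}$
\begin{equation}
\label{key}
\Delta v\ge n\big(e^{(v-\epsilon_t)/n}-1\big)\ge v-\epsilon_t .
\end{equation}
\end{prop}
\pf The Chern-Lu inequality reads $\Delta\log\tr_\omega\chi\ge-1-C\tr_\omega\chi$. At a maximum of $\log\tr_\omega\chi-C'H$, with $C'$ large, it gives $\tr_\omega\chi\le C$. So $\tr_\omega\chi\le e^{C\rho}$ everywhere. Since $\mu\le e^{C\rho}\chi^n$, the first claim follows.

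On balls of radius $e^{-C\rho}$ apply the interior Calabi estimate and the Schauder estimates. Their constants are polynomial in the inverse radius and in the ellipticity and H\"older bounds, so we get the second claim.

Hence the errors caused by transporting the equation by $F_t$ are at most $e^{C\rho-\tau/4}$. For small $c_0$ this gives $\omega+\ddc v>0$ and
\begin{equation}
\label{eqv}
(\omega+\ddc v)^n=e^{v+f}\omega^n,\qquad\|f\|_{C^3}\le\epsilon_t.
\end{equation}
Now use the inequality of arithmetic and geometric means.
\done

For $\delta>0$ put $\omega_\delta=C\chi+\ddc e^{\delta\varphi/n}$. This form has bounded potential, and $\omega_\delta\ge ce^{\delta\varphi/n}\omega$ if $C$ is large. The next lemma is a scaled Chern-Levine-Nirenberg inequality.

Its last assertion uses the theorem of Song-Sturm-Wang (\cite[theorem 1.2]{SSW2}, with \cite{SSW1}) that $\varphi$ extends continuously to the complement in $\X$ of the non-klt locus of $X_0$, and tends to $-\infty$ at that locus. Thus $e^\varphi$ is continuous on $\X$. (Their families are algebraic, and ours is pulled back from an algebraic one through the Hilbert scheme.)

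\begin{lm}
\label{cap}
Let $V\subset X_0$ have codimension at least $d\ge1$, and let $\alpha$ be $R$-small. Then
\[
\int_{\{y_V\ge R\}}(\omega_\delta+\alpha)\wedge\omega_\delta^{n-1}\le CR^{-d},\quad\text{hence}\quad\int_{\{y_V\ge R\}}e^{\delta\varphi}(1+\tr_\omega\alpha)\le CR^{-d}.
\]
If $d\ge2$, both integrals are $o(R^{-d})$ as $R\to\infty$, uniformly in $t$.
\end{lm}
\pf We prove the first bound for any product of $n$ forms, each equal to $\omega_\delta$, $\chi$ or an $R$-small form. Let $\zeta=1-\theta(2y_V/R)$, and let $\Theta$ be a product of $n-1$ such forms. By (\ref{cut}) there is an $R$-small $\alpha'$ such that for any smooth $v$
\begin{equation}
\label{CLN}
\int\zeta\,\ddc v\wedge\Theta\le\sup|v|\int_{\{y_V\ge R/2\}}\alpha'\wedge\Theta .
\end{equation}
This removes the factors $\omega_\delta$ one at a time. We are left with integrals of $\chi^{n-i}\wedge\alpha_1\wedge\dots\wedge\alpha_i$ over $\{y_V\ge cR\}$, where the $\alpha_j$ are $R$-small.

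If $i\ge d$, the integral over all of $X_t$ is $O(R^{-d})$ by Stokes' theorem. If $i<d$, write $\chi^{n-i}$ as an average of linear spaces of codimension $n-i>\dim V$. Those that meet $\{y_V\ge cR\}$ lie within $Ce^{-cR}$ of a fixed proper subvariety of the Grassmannian, so they have measure $O(e^{-cR})$. On each linear section of $X_t$ the integral of $\alpha_1\wedge\dots\wedge\alpha_i$ is bounded. So these terms are $O(e^{-cR})$.

Given $\epsilon>0$, approximate $e^{\delta\varphi/n}$ uniformly by a smooth function on $\mathbb P^M\times B$. This gives $\omega_\delta\le C_\epsilon\chi+\ddc v$ with $|v|\le\epsilon$. Let $M_j(R)$ be the integral of $\omega_\delta^j\wedge\chi^{n-1-j}\wedge\alpha$ over $\{y_V\ge R\}$. By (\ref{CLN}) and the first part,
\[
M_j(R)\le C_\epsilon M_{j-1}(R/2)+C\epsilon R^{-d}.
\]
If $d\ge2$, then $M_0=O(e^{-cR})$, so $M_j=o(R^{-d})$ by induction. The same argument applies to $\omega_\delta^j\wedge\chi^{n-j}$.
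\done

Let $h\ge0$ be a smooth function on $\X$, supported in the interior of a set $K=\{\rho\le\rho_0\}$. On $X_t$ define
\[
G=(1-\Delta)^{-1}h,\qquad0\le G\le\sup h.
\]
By (\ref{H}) and the maximum principle, $(1-\Delta)G=h$ has at most one bounded solution on $X_0^{\rm reg}$. So $G$ converges locally smoothly to that solution, which we also call $G$. From now on constants may depend on $h$.

\begin{lm}
\label{green}
$|\nabla G|\le CG$ off $K$, and $G\le Ce^{3\delta\varphi}$ for some $\delta>0$ independent of $h$.
\end{lm}
\pf We use standard consequences of the lower Ricci bound, which need no lower bound on volumes (see \cite{Li}). The first claim is the Cheng-Yau gradient estimate.

Let $D$ be the $g_t$-distance to $K$, and let $D(p)>1$. By Laplacian comparison, $1+c_n{\rm dist}(p,\cdot)^2$ is a supersolution for $\Delta-1$ on $B(p,1)$. So $G(p)\le(1+c_n)^{-1}\sup_{B(p,1)}G$, and iteration gives $G\le Ce^{-c_n'D}$.

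Apply lemma \ref{cap} to $V=\Sigma$ with the weight $e^{\varphi/4n}\ge c\rho^{-1/2}$. Summing over dyadic $R$ gives $\int\rho^{1/4}\le C$. The function $f=C-\varphi\ge1$ satisfies $\Delta f\ge-nf$ and $f\le C\log\rho$. The mean value inequality, Jensen's inequality and the Bishop-Gromov inequality give in turn
\[
f(p)\le\frac{C}{{\rm Vol}\,B(p,1)}\int_{B(p,1)}\log\rho\le C\log\frac C{{\rm Vol}\,B(p,1)}\le C_1D(p)+C,
\]
with $C_1$ independent of $h$. The second claim follows.
\done

We will also use the following form of Savin's small perturbation theorem (\cite{Savin}).

\begin{lm}
\label{savin}
(Savin) Let $\hat\omega$ belong to a $C^\infty$-bounded, uniformly positive family of K\"ahler forms on the unit ball. Suppose $\hat\omega+\ddc v>0$ and $(\hat\omega+\ddc v)^n=e^{v+f}\hat\omega^n$. If $\epsilon=\|v\|_{C^0}+\|f\|_{C^3}$ is small enough, then $\|v\|_{C^2}\le C\epsilon$ on the half ball.
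\end{lm}
Savin's theorem gives a $C^{2,\alpha}$ bound when $f=0$. One removes $f$ by the implicit function theorem, and the linear bound follows from the Schauder estimate.

\section{The approximate metric on the necks}
In sections 4 and 5 we assume $S\ne\emptyset$. Normalize the conductor divisor in the normalization of $X_0$. By adjunction (\cite[chapters 4, 5]{Kol}), the result together with the different is a log canonical pair. It contains $\tilde S$ as a dense open set disjoint from the different, and its log canonical divisor is the pull-back of $K_{X_0}$.

A log canonical pair with ample log canonical divisor has a unique \ke metric of finite energy, which is smooth away from the singularities and the boundary (\cite[theorem C]{BG}). By uniqueness this metric descends to $S$:
\[
\omega_S=\chi_S+\ddc\varphi_S,\qquad\omega_S^{n-1}=e^{\varphi_S}\mu_S,\qquad-C\log y\le\varphi_S\le C,
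\]
where $\chi_S=\chi|_S$. For the lower bound, construct the subsolution of proposition \ref{C0} on a log resolution, using the components of the preimage of $Z$, and apply the comparison principle of \cite{BEGZ}.

We pull these objects back to $\N$ by $\xi$. In the proofs of this section $y$ means $y(\xi)$. The functions
\[
f_{a,b}(x)=-2\log\Big(\frac{b-a}\pi\sin\frac{\pi(x-a)}{b-a}\Big)
\]
solve $f''=2e^f$ on $(a,b)$, and $f_{0,T}=-2\log\ell$. The approximate metric is
\[
\hat\omega=\omega_S+2\ell^{-2}\dx .
\]
By (\ref{q}), $\chi=\chi_S+\ddc q$. Therefore
\begin{equation}
\label{w}
\omega=\hat\omega+\ddc w,\qquad\omega^n=e^w\hat\omega^n,\qquad w=\varphi+q-\varphi_S+2\log\ell .
\end{equation}
The goal of this section is the estimate of $w$ in proposition \ref{decay}.

\begin{lm}
\label{bar}
Let $0\le\varsigma\le\lambda\le c$ and $M\ge0$. Suppose that on a box
\[
\omega'=(1+\varsigma)\chi_S+\ddc\psi>0,\qquad\omega'^n=2n\,e^{\psi-W}\mu_S\wedge\dx .
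\]
Let $f''>0$ on $(x_1,x_2)$, put $\Psi=\psi-\varphi_S-f(x)$, and fix a sign. If
\[
\pm\big(W+\log(f''/2)-f\big)\le M+\lambda y\ \text{ inside},\qquad\pm\Psi\le M+\lambda y\ \text{ on the boundary},
\]
then $\pm\Psi\le M+C\lambda y$ on the box.
\end{lm}
\pf Choose $P=\varphi_S+cy+C$ with $P\sim y$ and $\ddc P\le\omega_S$. Choose $C_2\ge1$ with $C_2P\ge y+|\varphi_S|$, and let $\lambda'=C_2\lambda\le1/2$. The function $\pm(\Psi-\varsigma\varphi_S)-\lambda'P$ is at most $M$ on the boundary. At an interior maximum,
\[
\pm\omega'\le\pm\big((1+\varsigma\pm\lambda')\omega_S+f''\dx\big).
\]
Taking top powers gives $\pm\Psi\le M+\lambda y+2n\lambda'$ there. So the maximum is at most $M+2n\lambda'$.
\done

\begin{lm}
\label{dip}
Let $R$ be large and let $f(z)$ be subharmonic on $\{R\le-\log|z|^2\le4R\}$. Suppose $f\le M$, the means of $f$ over the circles $|z|={\rm const}$ are at least $-M$, and $|z\partial_zf|\le e^{C_3R}$. Then $f\ge-C(M+e^{-R})$ on $\{-\log|z|^2=2R\}$, where $C$ depends only on $C_3$.
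\end{lm}
\pf The circle mean is a convex function of $x=-\log|z|^2$ with values in $[-M,M]$. So the Riesz mass of $\{|x-2R|\le R/2\}$ is $O(M/R)$. Use the coordinate $\log z$ around the given point. Since $M-f\ge0$, the mean of $f$ over the unit disc is at least $-CM$, and hence so is its mean over the unit circle. By Jensen's formula, the mean over the circle of radius $e^{-(C_3+1)R}$ is smaller by at most $CR\cdot M/R$. That mean differs from the central value by $O(e^{-R})$.
\done

\begin{prop}
\label{bdd}
(1) There is $A_2$ such that $\varphi\le C-\log\ell$ on $\N\cap\{\ell\ge A_2y\}$.\\
(2) $|w|\le C$ where $C\le x\le\tau/\log^3\tau$ and $y\le x/\log x$.
\end{prop}
\pf Consider a point with $x=R\le T/2$ large and $y\le Y=R/2A_1$. Apply lemma \ref{bar} to $\psi=\varphi+q$, $W=0$ and $f=f_{R/2,3R/2}$. On $\{y=Y\}$ we have $\Psi\le C\log R$, so we may take $\lambda=C\log R/R$. This gives
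\begin{equation}
\label{up}
\varphi+q\le\varphi_S-2\log x+C+Cy\,\frac{\log x}x,
\end{equation}
which implies (1) and the upper bound in (2).

For the lower bound, let $R\le\tau/\log^3\tau$ be large and fix $\xi$ with $y(\xi)\le3R/\log R$. Put $L=R\log^2R$. For $s\in\mathbb R$ let
\[
W_s=\log\big(1+e^{(s-\rho)/R}\big).
\]
Regard $s$ as the real part of a complex variable. For $\varsigma=C/R$, the form $\varsigma\chi+\ddc W$ is semipositive on $X_t\times\mathbb C$. By the Aubin-Yau theorem we can solve
\[
\big((1+\varsigma)\chi+\ddc\psi_s\big)^n=e^{\psi_s-W_s}\mu\quad\text{on }X_t .
\]
These are \ke metrics twisted by that form. For a smooth family of compact manifolds and a semipositive twisting form, the fibrewise twisted \ke metrics define a semipositive form on the total space (Schumacher \cite{Sch}, P\u aun \cite[section 3.2]{Paun}). That is, $(1+\varsigma)\chi+\ddc\psi\ge0$ on $X_t\times\mathbb C$.

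Put $\tilde\psi_s=\psi_s+(1+\varsigma)q$. This is plurisubharmonic on the product of the fibre over $\xi$ with $\mathbb C$. Fix $x_0\in[R,4R]$, and let $g(s)$ be the mean of $\tilde\psi_s$ over the circle $x=x_0+s$ in that fibre. Then $g$ is convex on $[0,2L]$. We estimate it at $2L$, $L$ and $0$.

The maximum principle gives
\begin{equation}
\label{crude}
\varphi+W_s\le\psi_s\le C+s/R\qquad(s\ge0).
\end{equation}
The function $\tilde\psi_s$ satisfies the equation in lemma \ref{bar} with $W=W_s+\varsigma q$. For $x\le3L$, formula (\ref{rho}) gives
\[
W=\max(-\sigma,0)+O(1+y/R),\qquad\sigma=(x-s)/R .
\]
We apply the lemma twice, with $Y=L/2A_1$, $M=C$ and $\lambda=C/R$. Note that $Y/R\sim\log^2R$.

For $s=2L$ take $f=f_{2L,2L+5R}$. By (\ref{crude}), $\Psi\le C\log^2R$ on $\{y=Y\}$. So
\[
g(2L)\le\varphi_S(\xi)-2\log R+C .
\]
For $s=L$ take the interval $(L/2,3L/2)$ and
\[
f=\log\big(e^{-\sigma/3}+e^{-2\sigma/3}\big)-2\log R .
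\]
Both $f-\max(-\sigma,0)$ and $\log f''$ equal $-|\sigma|/3-2\log R+O(1)$, so the interior hypothesis holds. By (\ref{crude}) and proposition \ref{C0}, $\Psi\ge|\sigma|/3-C\log R-Cy/R$. On the boundary either $|\sigma|$ or $y/R$ is at least $c\log^2R$, so the boundary hypothesis holds. Thus
\[
g(L)\ge\varphi_S(\xi)-2\log R-C .
\]
Convexity now gives $g(0)\ge2g(L)-g(2L)\ge\varphi_S(\xi)-2\log R-C$.

Choose $C_4$ with $C_4H\ge|\varphi|$. At a maximum of $\psi_0-(1+\varsigma)\varphi-C_4\varsigma H$ we have $(1+\varsigma)\chi+\ddc\psi_0\le C\omega$. Since $W_0$ is bounded, $\psi_0\le\varphi+C$ there. Hence $\psi_0\le\varphi+C+C\rho/R$ on $X_t$.

It follows that the subharmonic function $\varphi+q-\varphi_S(\xi)+2\log R$ on the annulus $R\le x\le4R$ has circle means at least $-C$. It is bounded above by (\ref{up}), and its gradient is at most $e^{CR}$ by proposition \ref{poly}. By lemma \ref{dip} it is bounded below on $x=2R$.
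\done

\begin{prop}
\label{decay}
For $0<\varepsilon<1/10$ we have $|w|\le C_\varepsilon\ell^{-\varepsilon/4}$ on $\N\cap\{y\le\ell^{1-\varepsilon}\}$.
\end{prop}
\pf We may assume that the point has $x=R\le T/2$ with $R$ large. Put
\[
Y=R^{1-2\varepsilon/3},\qquad x_1=R^{1-\varepsilon/2}.
\]
We apply lemma \ref{bar} to $\psi=\varphi+q$ with $W=M=0$ and $\lambda=C\log R/Y$. We use a function $f_+$ for the upper bound and a function $f_-$ for the lower bound.

If $R\ge\sqrt\tau$, take $x_2=T-x_1$, $f_+=f_{x_1,x_2}$ and $f_-=f_{-Cx_1,T+Cx_1}$. If $R<\sqrt\tau$, take $x_2=R^{3/2}$, $f_+=f_{x_1,x_2}$ and $f_-=-2\log(x+Cx_1)-Cx/x_2$. In both cases $f_-''\ge2e^{f_-}$.

By proposition \ref{bdd}, $|w|\le C$ on the ends $x=x_1,x_2$. So $\pm\Psi\le0$ there if $C$ is large. On $\{y=Y\}$ we have $\pm\Psi\le C\log R$, by proposition \ref{C0} in the first case and by proposition \ref{bdd} in the second. So the lemma applies. At the given point, $\lambda y=O(R^{-\varepsilon/3}\log R)$ and $f_\pm+2\log\ell=O(R^{-\varepsilon/2})$.
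\done

\section{The Green function on the necks}
Take $\delta$ from lemma \ref{green}, and put $\varepsilon=\min(\delta/3,1/20)$ and $b=\varepsilon/8$. With $A_3$ large, define on $\N$
\[
\beta=\theta\big(2A_3\,y/\ell^{1-\varepsilon}\big),\qquad m=2\ell^{-2}|\nabla x|^2 .
\]
The function $\beta$ extends smoothly by zero to the whole fibre. Let $\hat\Delta$ be the Laplacian of $\hat\omega$. For functions $\gamma$ of $x$,
\begin{equation}
\label{lap}
\Delta\gamma=m\hat\Delta\gamma,\qquad\hat\Delta\ell^a=\frac a2\Big((a-1)\cos^2\frac{\pi x}T-\sin^2\frac{\pi x}T\Big)\ell^a .
\end{equation}

\begin{lm}
\label{side}
Let $D_R=\N\cap\{R\le\ell\le2R,\ R^{1-\varepsilon}/2A_3\le y\le2R/A_3\}$, and let $\alpha$ be $R^{1-\varepsilon}$-small. Then
\[
\int_{D_R}G(1+|\varphi|)(1+m+\tr_\omega\alpha)\le CR^{-2-\varepsilon}.
\]
Consequently
\begin{equation}
\label{dbeta}
\int_{\supp d\beta}G\,\ell^{2+\varepsilon/2}\big(1+m+|\nabla\beta|^2+|\Delta\beta|\big)\le C .
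\end{equation}
\end{lm}
\pf By lemma \ref{green} and proposition \ref{bdd}(1), $G(1+|\varphi|)\le CR^{-\delta}e^{\delta\varphi}$ on $D_R$. So it suffices to bound $\int_{D_R}e^{\delta\varphi}(1+m+\tr_\omega\alpha)$ by $CR^{-2+2\varepsilon}$. Except for the term $m$, this is lemma \ref{cap} with $V=Z$.

Take a product $\zeta$ of cut-off functions of $\rho/R$, $y/R$ and $y/R^{1-\varepsilon}$, equal to $1$ on $D_R$ and supported in $\N\cap\{\ell\sim R,\ y\ge cR^{1-\varepsilon}\}$. Then
\[
\int\zeta\,\ell^{-2}\dx\wedge\omega_\delta^{n-1}=-\int\log(\ell/R)\,\ddc\zeta\wedge\omega_\delta^{n-1}\le CR^{-2+2\varepsilon}
\]
by (\ref{cut}) and lemma \ref{cap}. This bounds the term $m$.

The part of $\supp d\beta$ where $R\le\ell\le2R$ lies in $D_R$. There $|\nabla\beta|^2+|\Delta\beta|\le C(m+\tr_\omega\alpha)$ for a suitable $\alpha$. Summing over dyadic $R$ gives (\ref{dbeta}).
\done

For a function $\gamma(\ell)$ put $\Er[\gamma]=\Delta(\beta\gamma)-\beta\hat\Delta\gamma$. By (\ref{lap}),
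\begin{equation}
\label{err}
|\Er[\gamma]|\le C\big(|\gamma|+\ell|\gamma'|+\ell^2|\gamma''|\big)\,\mathsf e,
\end{equation}
where $\mathsf e=\beta|m-1|+{\bf 1}_{\supp d\beta}(1+m+|\nabla\beta|^2+|\Delta\beta|)$. For $t\ne0$, integration by parts gives
\begin{equation}
\label{id}
\int\beta G\,(1-\hat\Delta)\gamma=\int h\beta\gamma+\int G\,\Er[\gamma].
\end{equation}
This also holds with the locally constant factor $k^{-2}$ inserted.

\begin{prop}
\label{weight}
We have
\[
\int G\,\ell^{2+b/2}\,\mathsf e\le C,\qquad\int_{\{\ell\ge R\}}\beta G(1+m)\le CR^{-2}.
\]
\end{prop}
\pf Put $I_a=\int\beta G\ell^a$ and $J_a=\int\beta G\ell^a|m-1|$. Let $\lambda_i$ be the eigenvalues of $\hat\omega$ with respect to $\omega$. By (\ref{w}),
\[
Q:=\sum(\lambda_i-1-\log\lambda_i)=(1-\Delta)w .
\]
The number $m$ is the squared $\omega$-length of a $\hat\omega$-unit covector, so it lies between the least and the largest $\lambda_i$. Hence $m-1-\log m\le Q$, and
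\[
|m-1|\le C\big(Q+\sqrt Q\big)\le C\big(\ell^bQ+\ell^{-b}\big).
\]
Let $a\le2+b$. By proposition \ref{decay}, $|w|\le C\ell^{-2b}$ on $\supp\beta$. Together with lemma \ref{green} and (\ref{dbeta}), this gives
\[
\int\beta G\ell^{a+b}Q=\int w\,(1-\Delta)\big(\beta G\ell^{a+b}\big)\le C(I_{a-b}+J_{a-b}+1).
\]
(The set $K$ contributes $O(1)$.) Therefore
\begin{equation}
\label{J}
J_a\le C(I_{a-b}+J_{a-b}+1).
\end{equation}

Now take $a=2-b/2$. By (\ref{lap}), $(1-\hat\Delta)\ell^a\ge c\ell^a$. So (\ref{id}) gives $I_a\le C(J_a+1)$. For any fixed $L$, the part of $\supp\beta$ where $\ell\le L$ stays away from $\Sigma$. Thus
\[
I_a+J_a\le C(I_{a-b}+J_{a-b}+1)\le CL^{-b}(I_a+J_a)+C_L .
\]
Taking $L$ large gives $I_a+J_a\le C$. Then $J_{2+b/2}\le C$ by (\ref{J}). With (\ref{dbeta}), this is the first estimate.

Let $\gamma_R=\ell^2R^2/(\ell^2+R^2)$. It is an increasing concave function of $\ell^2$, and $\hat\Delta\ell^2\le\ell^2$. Hence
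\begin{equation}
\label{gR}
(1-\hat\Delta)\gamma_R\ge\frac{\ell^4R^2}{(\ell^2+R^2)^2}.
\end{equation}
By (\ref{err}) and the first estimate, the right side of (\ref{id}) is bounded for $\gamma=\gamma_R$. This gives the second estimate, since $1+m\le2+|m-1|$.
\done

The first estimate makes the tails of the following integral uniformly small. So as $t\to0$,
\begin{equation}
\label{Lam}
\int_{X_t}k^{-2}\big(h\beta\ell^2+G\,\Er[\ell^2]\big)\longrightarrow\Lambda(h):=\int_{X_0}k^{-2}\big(h\beta x^2+G\,(\Delta-1)(\beta x^2)\big).
\end{equation}

\begin{prop}
\label{pos}
$\Lambda(h)>0$ if $h\not\equiv0$ on $X_0$.
\end{prop}
\pf For $\gamma=\gamma_R-\ell^2$, the bracket in (\ref{err}) is at most $C\ell^2(\ell/R)^{b/2}$. So (\ref{id}), (\ref{gR}) and Fatou's lemma give
\begin{equation}
\label{pos1}
cR^2\int_{X_0\cap\{x\ge R\}}\beta G\le\Lambda(h)+CR^{-b/2}.
\end{equation}
We bound the left side from below. Take a component of $X_0^{\rm reg}$ on which $G>0$, and a component $S'$ of $\tilde S$ whose branch lies in it. Let $P$ be as in the proof of lemma \ref{bar}. On $(S',\omega_S)$, which has finite volume,
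\[
\int|\nabla(L-P)_+|^2=\int(L-P)_+\Delta_SP\le CL,\qquad\int(L-P)_+^2\ge cL^2
\]
for large $L$. So there are smooth domains $\Omega\Subset S'$ with arbitrarily small first Dirichlet eigenvalue $\lambda_1$. Let $\psi$ be the eigenfunction and let $a=1+b/4$. For small $\lambda_1$, the Hopf lemma gives
\[
(\hat\Delta-1)(x^{-a}\psi^2)=x^{-a}\Big(\big(\tfrac{a(a+1)}2-1-2\lambda_1\big)\psi^2+2|\nabla\psi|_{\omega_S}^2\Big)\ge cx^{-a}.
\]
Also $|\ddc(x^{-a}\psi^2)|_{\hat\omega}\le Cx^{-a}$.

Over a neighborhood of $\bar\Omega$, the metric $\hat\omega$ has bounded geometry after unwrapping the circle. By proposition \ref{decay} and lemma \ref{savin}, $|\omega-\hat\omega|_{\hat\omega}\to0$ there as $x\to\infty$. So for large $x$ the function $x^{-a}\psi^2$ is a subsolution for $\Delta-1$. It vanishes over $\partial\Omega$ and at infinity, so $G\ge cx^{-a}\psi^2$. Hence the left side of (\ref{pos1}) is at least $cR^{-b/4}$. For large $R$ this forces $\Lambda(h)>0$.
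\done

\section{Expansion of the \ke metric}
{\bf Proof of theorem \ref{A}:} Let $v$ be as in proposition \ref{poly}. The sign $\pm$ below is $+$ on $X_0$ and $-$ on $X_t$. Fix a small $\sigma>0$, and put $R=\sigma\tau$ and
\[
\eta=\theta(\ell/R)\,\theta(A_3y/R),
\]
where the first factor is $1$ outside $\N$. This is smooth, because $\ell<R$ on $\partial\N\cap\{y\le2R/A_3\}$ when $A_3$ is large. For small $t$, we have $\eta=1$ on $K$ and $\supp\eta\subset\{\rho\le CR\}\subset\{\rho\le c_0\tau\}$.

For $j=0,1$ let $v_j=\max(v-\epsilon_t,-j)$. By (\ref{key}), $\Delta v_j\ge v_j$ weakly. Since the potential of the other fibre is bounded above, $|v_j|\le C(1+|\varphi|)$. Testing against $\eta G$ gives
\begin{equation}
\label{test}
\int hv_j\le\mathcal B(v_j),\qquad\mathcal B(f):=\int f\big(\Delta(\eta G)-\eta\Delta G\big).
\end{equation}
By lemma \ref{green},
\[
|\mathcal B(f)|\le C\int_{\supp d\eta}|f|\,G\big(1+|\nabla\eta|^2+|\Delta\eta|\big).
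\]

Consider the points of $\supp d\eta$ where $\beta<1$. Those in $\N\cap\{R\le\ell\le2R\}$ belong to $D_R$, where lemma \ref{side} applies. At the others, $\eta=\theta(A_3y/R)$ and $y\ge R/A_3$, so lemma \ref{cap} applies with $V=Z$, because $G(1+|\varphi|)\le Ce^{\delta\varphi}$. Therefore
\begin{equation}
\label{off}
\mathcal B\big((1-\beta)v_j\big)=o(\tau^{-2}).
\end{equation}

If $X_0$ is normal, then $Z=\Sigma$ and there is no neck. The same argument gives $\int hv_0=o(\tau^{-d})$ on both fibres. So $u=o(\tau^{-d})$ in $L^1_{\rm loc}$. On compact sets $u$ solves a linear uniformly elliptic equation. Its coefficients are bounded in $C^\infty$ and converge to those of $\Delta-1$, and its right side is $O(|t|)$. Hence $u=o(\tau^{-d})$ in $C^\infty_{\rm loc}$. Since $F_t^*\omega_t=\omega_0+\ddc u+O(|t|)$, this proves (2).

Now let $X_0$ be non-normal. On $\supp\beta$ we have $\eta=\theta(\ell/R)$ for small $t$. So proposition \ref{weight} gives
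\begin{equation}
\label{on}
|\mathcal B(\beta f)|\le CR^{-2}\sup\{|f|:\ \beta>0,\ R\le\ell\le2R\},
\end{equation}
with $C$ independent of $\sigma$. On this set $F_t$ is exponentially close to the map that preserves $(\xi,z)$. By lemma \ref{chart} and proposition \ref{poly}, we may use that map instead, and $q$ changes by $o(1)$ under it. Proposition \ref{decay} on both fibres then gives
\[
v=\pm2\log\frac{\pi x/T}{\sin(\pi x/T)}+o(1)=\pm\frac{\pi^2\ell^2}{3k^2\tau^2}+O(\sigma^4)+o(1).
\]
For $j=0$, estimates (\ref{test})--(\ref{on}) give $\int hv_0\le C\tau^{-2}$. As above, $\tau^2u$ is bounded in $C^\infty_{\rm loc}$.

For $j=1$ they give
\[
\tau^2\int hv\le\pm\frac{\pi^2}3\mathcal B(k^{-2}\beta\ell^2)+O(\sigma^2)+o(1).
\]
Integration by parts and (\ref{lap}) give
\[
\mathcal B(k^{-2}\beta\ell^2)=\int k^{-2}\big(h\beta\ell^2+\eta G\,\Er[\ell^2]\big)-2\int k^{-2}\eta\beta G\,\ell^2\sin^2\frac{\pi x}T .
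\]
The last integral is absent on $X_0$. On $X_t$ it is at most $C\tau^{-2}\int_{\{\ell\le2R\}}\beta G\ell^4\le C\sigma^2$, by proposition \ref{weight}. The first integral tends to $\Lambda(h)$, as in (\ref{Lam}).

Let $t\to0$ and then $\sigma\to0$, and use both signs. We find that every limit $E$ of $\tau^2u$ satisfies $\int hE=\frac{\pi^2}3\Lambda(h)$ for all $h\ge0$. So the limit is unique, and $\Delta E=E$. By proposition \ref{pos} and the strong maximum principle, $E>0$. In particular $\ddc E$ vanishes nowhere, which proves (1).
\done

{\bf Remark:} By (\ref{Lam}), in the sense of distributions
\begin{equation}
\label{Eis}
E=\frac{\pi^2}3\Big(\Gamma+(1-\Delta)^{-1}(\Delta-1)\Gamma\Big),\qquad\Gamma=k^{-2}\beta x^2 .
\end{equation}
On a punctured hyperbolic curve this is the resolvent formula for the Eisenstein series in \cite{OW}.

\section{The surface case}
By theorem \ref{A} we may assume that $X_0$ is a normal surface. Then $\Sigma$ is finite. Near the quotient singularities $\omega_0$ is a smooth orbifold metric, by Kobayashi's existence theorem (\cite{Kob}) and the uniqueness in \cite{BG}.

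Let $o$ be one of the other singular points, and let $U$ be a small neighborhood of $o$ in $\X$. Put $N=3$ for elliptic type and $N=4$ for cusp type. With a generator $\Omega$ of $m_0K_{\X/B}$ on $U$, let
\[
\phi=\log\big(\omega^2/|\Omega|^{2/m_0}\big),\qquad r=e^{-\phi/N}.
\]
Then $\omega=\ddc\phi$, and $\phi-\varphi$ is smooth on $U$. Put
\[
p(s)=(s^2-2s-N)/N .
\]
The roots of $p$ are $\kappa_o$ and $2-\kappa_o$, where $\kappa_o=1+\sqrt{1+N}$ is $3$ or $1+\sqrt5$.

We will use the following result of Schumacher (\cite{Sch}). On $\X\setminus X_0$ define $\mathfrak c$ by
\[
(\chi+\ddc\varphi)^3=3\,\mathfrak c\,\omega^2\wedge i\,dt\wedge d\bar t,
\]
where $\ddc$ is taken on the total space. Then $(1-\Delta)\mathfrak c\ge0$ on each fibre. Consequently $\mathfrak c\ge0$, and $\chi+\ddc\varphi\ge0$ on the total space.

\subsection{The upper bound}
Asymptotics at these ends are studied in \cite{Kob,DFS}. We need only the following.

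\begin{lm}
\label{end}
On $X_0\cap U$ we have $r\sim\rho$ and $|\nabla\phi|^2=N+O(1/r)$, and $\omega_0$ has bounded geometry on the universal cover.
\end{lm}
\pf A finite \'etale cover of a punctured neighborhood of $o$ is a quotient of a domain $\{\hat r>C\}$ (see \cite{Kob}). Here $\hat r={\rm Im}\,z_1-|z_2|^2$ on $\mathbb C^2$ for elliptic type, and $\hat r=({\rm Im}\,z_1\,{\rm Im}\,z_2)^{1/2}$ on a product of half planes for cusp type. The function $\hat r$ descends to this cover, $\hat r\sim\rho$, and $dz_1\wedge dz_2$ generates its canonical sheaf.

Let $\psi=-N\log\hat r$ and $\hat\omega=\ddc\psi$. This is the homogeneous metric, and one computes
\[
\hat\omega^2=c\,e^\psi|dz_1\wedge dz_2|^2,\qquad|\nabla\psi|^2_{\hat\omega}=N,\qquad\ddc\hat r\le0.
\]
Its Laplacian satisfies $(\hat\Delta-1)\hat r^s=p(s)\hat r^s$.

The function $w=\log(\omega_0^2/\hat\omega^2)$ is $O(\log\hat r)$ by proposition \ref{C0}, and $\hat\Delta w\ge w$. Since $p(\pm1)\le0$, comparison with $C/\hat r+\epsilon\hat r$, with $\epsilon\to0$, gives $w\le C/\hat r$. Next, $\psi'=-N\log(\hat r+C)$ satisfies
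\[
(\ddc\psi')^2=\Big(\frac{\hat r}{\hat r+C}\Big)^3\hat\omega^2\ge e^{\psi'-\psi}\hat\omega^2 .
\]
Comparing $\psi+w$ with the subsolution $\psi'-\epsilon\hat r$ gives $w\ge-C/\hat r$. By lemma \ref{savin}, $w=O(1/\hat r)$ in $C^2$, and by elliptic regularity in every $C^j$. Finally, $\phi-\psi-w$ is a multiple of the logarithm of the modulus of a unit, so it is a constant plus $O(e^{-c\hat r})$, with derivatives.
\done

\begin{prop}
\label{supper}
Let $\kappa=\min_o\kappa_o$. Then $u=O(\tau^{-\kappa})$ in $C^\infty_{\rm loc}$. If all singularities are quotient singularities, then $u=O(e^{-c\tau})$.
\end{prop}
\pf Near a point $o$ as above, let $L=c\tau$ and $f=C_5-4\log(1-r/L)$. By lemma \ref{end}, $\Delta f\le C(1-r/L)^{-2}$. For large $C_5$, the first inequality in (\ref{key}) and the maximum principle give $u\le f$. After decreasing $c_0$, we get $u\le C$ on $U\cap\{\rho\le c_0\tau\}$.

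Since $\Delta\phi=2$, lemma \ref{end} gives $(\Delta-1)r^s=(p(s)+O(1/r))r^s$. As $p(\kappa_o-1/2)<0$, the function $r^{\kappa_o}+r^{\kappa_o-1/2}$ is a supersolution for $\Delta-1$ near $o$. Cutting it off and adding a large constant gives a positive supersolution $P_o$ on $X_0^{\rm reg}$.

Near a quotient singularity the inverse of the distance to the point is a supersolution, because the real dimension is four. In the same way we get a supersolution $P'\ge1$ on $X_0^{\rm reg}$ that is at least $e^{c\rho}$ near these points. There $u\le C\log\tau$ by proposition \ref{C0}. So (\ref{key}) and the maximum principle on $\{\rho\le c_0\tau\}$ give
\[
u\le C\sum_o\tau^{-\kappa_o}P_o+Ce^{-c\tau}P' .
\]

For the opposite bound, take holomorphic product coordinates $(z,t)$ near a point of $X_0^{\rm reg}$. Let $\Phi$ be the logarithm of the density of $\omega^2$, and put
\begin{equation}
\label{f}
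f_z(t)=\Phi(z,t)-\Phi(z,0)=u(z)+O(|t|).
\end{equation}
This function is continuous, and subharmonic for $t\ne0$ by Schumacher's theorem. So it is subharmonic on the disc, and its circle means are non-negative.

Let $V$ be the lift of $\partial/\partial t$ from section 2.1. Differentiating the equation along $V$ and using proposition \ref{poly} gives $|(1-\Delta)V\varphi|\le e^{C\tau}$ on $X_t$. Hence $|V\varphi|\le e^{C\tau}$ and $|t\partial_tf_z|\le e^{C\tau}$. Lemma \ref{dip}, in the variable $t$, now turns the upper bound for $f_z$ into a lower bound of the same form. Elliptic regularity finishes the proof, as in section 6.
\done

\subsection{The lower bound}
Fix a point $o$ with $\kappa_o=\kappa$.

\begin{lm}
\label{fibre}
We have $r\sim\rho$ on $U\setminus\{o\}$. For small $\sigma$, on $X_t\cap U\cap\{r\le\sigma\tau\}$ we have
\[
(\Delta-1)r^s=\big(p(s)+O(1/r+r/\tau)\big)r^s .
\]
\end{lm}
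\pf We first claim that $\phi\ge-N\log\rho-C$. For cusp type this is proposition \ref{C0}. For elliptic type, the proof of (\ref{nu}) applies on $U$, because $\varphi$ is bounded on $\partial U$. So we only need that no three components of log discrepancy zero meet over $o$.

Suppose they do. Then a dlt modification of $(\X,X_0)$ has a zero-dimensional log canonical centre over $o$. By \cite[theorem 4.40]{Kol}, the centres that are minimal among those meeting the fibre over $o$ all have the same dimension. So the strict transform of $X_0$ contains a zero-dimensional centre over $o$. By adjunction there are then two divisors of discrepancy $-1$ over $(X_0,o)$. But a singularity of elliptic type has only one. This proves the claim.

With lemma \ref{end} and the proof of proposition \ref{supper}, we get $|u|\le C$ on $U\cap\{\rho\le c_0\tau\}$. So $r\sim\rho$ there. On the rest of $X_t\cap U$, the maximum principle gives $\phi\le-N\log\tau+C$. Hence $r\sim\rho$ on all of $U\setminus\{o\}$.

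On $\partial U$ we have $|u|\le C/\tau$. Comparing $v$ with $CH/\tau$ on both fibres, by (\ref{key}) and (\ref{H}), gives $|u|\le C\rho/\tau$ on $U\cap\{\rho\le c_0\tau\}$. By (\ref{eqv}) and lemma \ref{savin}, $u=O(r/\tau)$ in $C^2(\omega_0)$ for $r\le\sigma\tau$. So $|\nabla\phi|^2=N+O(1/r+r/\tau)$ on $X_t$, and the formula follows.
\done

{\bf Proof of theorem \ref{B}:} By proposition \ref{supper}, only the lower bound remains. We show that $\mathfrak c$ has a definite mass near $o$, and then carry this information to a fixed compact set.

Take ambient coordinates $\zeta$ centred at $o$, one of which is $t$, and let $\tilde\rho=-\log|\zeta|^2\le\tau$. By lemma \ref{fibre}, $|\phi+N\log\tilde\rho|\le C_6$. The function $\phi$ is continuous and plurisubharmonic on the threefold $U\setminus\{o\}$. So is
\[
\phi'=-N\log R'+C_6+1+\max\big(1-\tilde\rho/R',\,2-2\tilde\rho/R'\big).
\]
For large $R'$, the set $\{\phi<\phi'\}$ contains the sphere $\{\tilde\rho=R'\}$ and lies in a shell $\{R'/M\le\tilde\rho\le MR'\}$, with $M$ independent of $R'$. By the Lelong-Jensen formula, $(\ddc\phi')^3$ has mass at least $cR'^{-3}$ on that sphere.

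Apply the Bedford-Taylor comparison principle with $R'=MR$. The measure $(\ddc\phi)^3$ does not charge $X_0\setminus\{o\}$, so
\begin{equation}
\label{mass}
\int_{\{\tau\ge R\}}\Big(\int_{X_t\cap U\cap\{R\le\tilde\rho\le M^2R\}}\mathfrak c\Big)\,i\,dt\wedge d\bar t\ \ge\ cR^{-3}.
\end{equation}

Fix $t$ with $\tau\ge R$. Put $a=2-\kappa\le-1$ and $L=\sigma R$, and let
\[
f_1=r^a\big(1+r^{-1/2}-2(r/L)^{1/2}\big),\qquad f_2=\epsilon L^a(r/L)^{-N}.
\]
We have $p(a-1/2)>0=p(a)>p(a+1/2)$. By lemma \ref{fibre}, for small $\sigma$ and large $r_0$,
\[
(\Delta-1)f_1\ge cr^a\big(r^{-1/2}+(r/L)^{1/2}\big)\ge cL^a\qquad\text{on }\{r_0\le r\le L\}.
\]
The function $f_2$ is a multiple of $e^\phi$, so $(\Delta-1)f_2\ge f_2$ everywhere on $X_t\cap U$. For a small fixed $\epsilon$, we have $f_1>f_2$ at $r=L/16$ and $f_1<0<f_2$ at $r=L$.

Let $f$ equal $f_1$ for $r\le L/16$, $\max(f_1,f_2)$ for $L/16\le r\le L$, and $f_2$ for $r\ge L$. Multiply it by $1-\theta(r/r_0)$ and extend it by zero to $X_t$. Then $f\ge0$, and weakly
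\[
(\Delta-1)f\ge cR^a\,{\bf 1}_{U\cap\{R\le\tilde\rho\le M^2R\}}-C\,{\bf 1}_{K_1},\qquad K_1=U\cap\{r_0\le r\le2r_0\}.
\]
By Schumacher's inequality, $\int\mathfrak c\,(\Delta-1)f=\int f(\Delta-1)\mathfrak c\le0$. Together with (\ref{mass}) this gives
\[
\int_{\{\tau\ge R\}}\Big(\int_{X_t\cap K_1}\mathfrak c\Big)\,i\,dt\wedge d\bar t\ \ge\ cR^{a-3}=cR^{-1-\kappa}.
\]

The set $K_1$ stays away from $\Sigma$, so it is covered by finitely many product charts. In each of them $\Phi_{t\bar t}\ge\mathfrak c$. Hence for some $z$, the function $f_z$ of (\ref{f}) has Riesz mass at least $cR^{-1-\kappa}$ on the disc $\{\tau\ge R\}$. By Jensen's formula, its mean over the circle $\{\tau=R/2\}$ is at least $cR^{-\kappa}$.

So on that circle there is a $t$ for which $u\ge c\tau^{-\kappa}$ at some point of a fixed compact set. Since $F_t^*\omega_t^2=e^{u+O(|t|)}\omega_0^2$, the lower bound follows.
\done

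\end{document}
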